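\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\lv}{\langle v\rangle}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Strong shocks and sharp quasineutral limit for VPL system]{Shock profiles of arbitrary strength and the sharp quasineutral Euler limit for the Vlasov-Poisson-Landau system}
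\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study planar shock waves for the Vlasov-Poisson-Landau system of ions with Coulomb collisions and Boltzmann electrons. Let $\eps$ be the Knudsen number and $\lambda$ the Debye length. For every Lax shock of the quasineutral Euler system, of any strength, and for all $\eps,\lambda>0$, we construct a nonnegative travelling wave joining the two Maxwellian end states. It is a weak solution satisfying the entropy inequality. Every such wave has thickness $O(\eps+\lambda^2/\eps)$, and so converges to the Euler shock when $\eps\to0$ and $\lambda^2/\eps\to0$. This condition is sharp. If the downstream flow is faster than the sound speed of the ion gas alone, as it is for all weak shocks, then convergence holds only if $\lambda^2/\eps\to0$. The proof is not perturbative. It rests on an entropy flux estimate that excludes cold states and on a Povzner inequality adapted to the electric field, both uniform in $\lambda/\eps$.
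\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The ions of a fully ionized plasma move in a self-consistent electric field and collide through the Coulomb force. If the electrons are massless and isothermal and the flow is planar, the ion distribution $F(t,x,v)\ge0$, with $x\in\R$ and $v\in\R^3$, and the potential $\phi(t,x)$ solve the Vlasov-Poisson-Landau (VPL) system
\begin{equation}\label{vpl}
\left\{\begin{aligned}
\partial_tF+v_1\partial_xF-\partial_x\phi\,\partial_{v_1}F&=\frac1\eps Q(F,F),\\
-\lambda^2\partial_x^2\phi&=\rho-e^\phi,\qquad \rho=\int_{\R^3}F\,dv.
\end{aligned}\right.
\end{equation}
Here $\eps$ is the Knudsen number and $\lambda$ is the Debye length. With $z=v-w$, $F_*=F(w)$ and $A(z)=|z|^2\mathrm{Id}-z\otimes z$, the collision operator is
\begin{equation}\label{Q}
Q(F,F)=\nabla_v\cdot\int_{\R^3}|z|^{-3}A(z)\{F_*\nabla_vF-F\nabla_wF_*\}\,dw.
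\end{equation}
As $\eps,\lambda\to0$ one expects $F$ to become the Maxwellian
\[
M_U=\rho(2\pi\theta)^{-3/2}\exp\Big(-\frac{|v-ue_1|^2}{2\theta}\Big),\qquad U=(\rho,u,\theta),
\]
with $\phi=\ln\rho$, where $U$ solves the quasineutral Euler system
\begin{equation}\label{euler}
\left\{\begin{aligned}
&\partial_t\rho+\partial_x(\rho u)=0,\\
&\partial_t(\rho u)+\partial_x(\rho u^2+\rho\theta+\rho)=0,\\
&\partial_t\big[\rho(\tfrac12u^2+\tfrac32\theta+\ln\rho-1)\big]+\partial_x\big[\rho u(\tfrac12u^2+\tfrac52\theta+\ln\rho)\big]=0.
\end{aligned}\right.
\end{equation}

Duan, Yang and Yu \cite{DYY} justified this limit for rarefaction waves of small strength. They took $\lambda=\eps^b$ with $\frac35\le b\le1$, which lies in the regime
\begin{equation}\label{regime}
\eps\to0,\qquad \lambda^2/\eps\to0,
\end{equation}
and they asked what happens when $\lambda^2\gg\eps$.

This paper treats shock waves. A shock produces entropy, so its kinetic counterpart is a layer in which collisions compete with the dispersion caused by charge separation. The first question is whether such a layer exists. The published constructions for the Boltzmann and Landau equations that we know of concern weak shocks without an electric field, and the large-amplitude case is singled out as a central open problem in \cite{Zu,ABN}. The second question is for which pairs $(\eps,\lambda)$ the layer shrinks to the Euler discontinuity. In rough form, our answers are as follows.

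\begin{theorem}\label{thm.rough}
Consider a Lax shock of \eqref{euler} of arbitrary strength, with speed $s$ and end states $U_\pm$.
\begin{itemize}
\item[(i)] For all $\eps,\lambda>0$, the system \eqref{vpl} has a nonnegative weak solution $(F,\phi)(x-st,v)$ that satisfies the entropy inequality and tends to $(M_{U_\pm},\ln\rho_\pm)$ as $x\to\pm\infty$.
\item[(ii)] In the regime \eqref{regime} these travelling waves, suitably translated, converge to the Euler shock in $L^1_{\rm loc}(\R;L^1_v)$ with every polynomial velocity weight.
\item[(iii)] Suppose that $(u-s)^2>\frac53\theta$ behind the shock, which holds for all weak shocks. If $\eps\to0$ and $\lambda^2/\eps\not\to0$, then no choice of translations makes them converge to the Euler shock.
\end{itemize}
\end{theorem}

Thus \eqref{regime} is exactly the range in which the quasineutral Euler limit holds for all shocks. In the opposite regime it fails even for arbitrarily weak ones.

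Section \ref{sec2} gives the precise statements, the related literature and the ideas of the proof. Section \ref{sec3} introduces an approximate problem in a slab. Section \ref{sec4} contains estimates at a fixed position, and Section \ref{sec5} the weighted estimates for large velocities. Existence is proved in Section \ref{sec6} and the limit is studied in Section \ref{sec7}. The approximate problem is solved in the appendix, Section \ref{sec8}.

\section{Main results}\label{sec2}

By a Galilean transformation, a reflection and a scaling, we may assume that the shock is at rest, that the ions flow from left to right, and that $\rho_-=1$. Measuring $x$ in units of $\eps$, we are led to
\begin{equation}\label{steady}
v_1\partial_xF-\phi'\partial_{v_1}F=Q(F,F),\qquad \beta^2\phi''=e^\phi-\rho,\qquad \beta:=\lambda/\eps.
\end{equation}

\subsection{Quasineutral Euler system and shock waves}
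Put
\[
J=\int v_1F\,dv,\qquad \Pi=\int v_1^2F\,dv,\qquad K=\int v_1|v|^2F\,dv.
\]
The fluxes conserved by \eqref{steady} are $\bj=(J,P,E)$, where
\begin{equation}\label{flux}
P=\Pi+e^\phi-\tfrac12\beta^2\phi'^2,\qquad E=\tfrac12K+J\phi.
\end{equation}
For a constant state $(M_U,\ln\rho)$ they equal the fluxes $\bj(U)$ of \eqref{euler}. Throughout the paper we fix an arbitrary supersonic upstream state,
\begin{equation}\label{super}
U_-=(1,u_-,\theta_-),\qquad \theta_->0,\qquad u_->(1+\tfrac53\theta_-)^{1/2}.
\end{equation}

\begin{lemma}\label{lem.RH}
There is exactly one state $U_+\ne U_-$ with $\bj(U_+)=\bj(U_-)$. It satisfies $\rho_+>1$ and $u_+^2<1+\frac53\theta_+$.
\end{lemma}

\begin{proof}
Given $J$ and $P$, we have $\rho=J/u$ and $\theta=Pu/J-u^2-1$. So $\theta>0$ on an interval $(u_1,u_2)$ with $u_1u_2=1$. It remains to solve $h(u):=\frac12u^2+\frac52\theta+\ln\rho=E/J$. The quadratic polynomial $uh'(u)=\frac32(1+\frac53\theta-u^2)$ is positive at $u_1$ and negative at $u_2$. Hence $h$ first increases and then decreases, and $u_-$ lies on the decreasing part. Since $h(u_2)-h(u_1)=\frac12(u_2^2-u_2^{-2})-2\ln u_2>0$, there is exactly one other root, and it lies on the increasing part.
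\end{proof}

We write $M_\pm=M_{U_\pm}$, $\phi_\pm=\ln\rho_\pm$ and $\bj_-=\bj(U_-)$. The Euler shock $(M^S,\phi^S)$ equals $(M_\pm,\phi_\pm)$ for $\pm x>0$.

\subsection{Notation and weak form}
All distributions are axisymmetric: they depend on $v=(v_1,v_\perp)$ through $v_1$ and $|v_\perp|$. We set $\lv=(1+|v|^2)^{1/2}$ and
\[
m_j=\int|v|^jF\,dv,\qquad \|F\|_k=\int\lv^k|F|\,dv,\qquad \cH(F)=\int v_1F\ln F\,dv.
\]
Double integrals are taken in $dv\,dw$. For $0\le\ell\le1$, let $Q_\ell$ be the operator \eqref{Q} with $|z|^{-3}$ replaced by $a=\max(|z|,\ell)^{-3}$, so that $Q_0=Q$. Its weak form is
\begin{equation}\label{weak}
\begin{gathered}
\langle Q_\ell,\psi\rangle=\frac12\iint a\,\cL\psi\,FF_*,\\
\cL\psi=A(z):(\nabla^2\psi+\nabla^2\psi_*)-4z\cdot(\nabla\psi-\nabla\psi_*).
\end{gathered}
\end{equation}
A \emph{collision sphere} is a set of pairs with fixed $v+w$ and $|z|$, parametrized by $\sigma=z/|z|$. On it $\cL\psi=4\Delta_\sigma(\psi+\psi_*)$. The entropy production is
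\[
D=\frac12\iint a\,|z\times(\nabla\ln F-\nabla\ln F_*)|^2FF_*=8\iint a\,|\nabla_\sigma\sqrt{FF_*}|^2.
\]
If $\Omega$ is a union of collision spheres, integration by parts in $\sigma$ gives
\begin{equation}\label{CS}
\Big|\frac12\iint_\Omega a\,\cL\psi\,FF_*\Big|\le D^{1/2}\Big(\iint_\Omega\frac{|\nabla\psi-\nabla\psi_*|^2}{|z|}FF_*\Big)^{1/2}.
\end{equation}

\begin{definition}\label{def}
A \emph{profile} is a pair $(F,\phi)$, with $F\ge0$ axisymmetric and $\phi\in C^1(\R)$, that has the following properties for every $k\ge1$.
\begin{itemize}
\item[(a)] $\sup_y\int_y^{y+1}[\rho+(1+\rho)m_k]\,dx<\infty$, and $\lv^{-3/2}\nabla_v\sqrt F\in L^2_v$ for a.e.\ $x$.
\item[(b)] $\cH(M_+)\le\cH(F)\le\cH(M_-)$, and $\frac d{dx}\cH(F)+D\le0$ in distributions.
\item[(c)] The equations \eqref{steady} hold in distributions, with $Q$ given by \eqref{weak}.
\item[(d)] $\int_y^{y+1}\|F-M_\pm\|_k\,dx\to0$, $\phi(y)\to\phi_\pm$ and $\phi'(y)\to0$ as $y\to\pm\infty$.
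\end{itemize}
It is \emph{centred} if $\pm\big[\cH(F(x))-\frac12(\cH(M_-)+\cH(M_+))\big]\le0$ for a.e.\ $\pm x>0$.
\end{definition}

By (a), the integral \eqref{weak} converges absolutely for a.e.\ $x$. By (b) and \eqref{CS}, it is locally integrable in $x$ for every $\psi$ whose second derivatives grow polynomially. Such test functions are therefore allowed in (c), and $\bj\equiv\bj_-$ for every profile.

\subsection{Main theorems}

\begin{theorem}\label{thm.ex}
Assume \eqref{super}. For every $\beta>0$ there exists a profile, and $\cH(M_-)>\cH(M_+)$. Every profile satisfies
\[
|\phi|+\beta|\phi'|\le C,\qquad \sup_y\int_y^{y+1}(\rho^{8/5}+\rho m_k)\,dx\le C_k\quad(k\ge1),
\]
with constants independent of $\beta$.
\end{theorem}

\begin{theorem}\label{thm.lim}
Assume \eqref{super}.

{\rm(i)} For all $k$ and $\eta>0$ there is $C_{k,\eta}$ such that, for all $\beta,T>0$, every centred profile satisfies
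\begin{equation}\label{upper}
\int_{-T}^T\big(\|F-M^S\|_k+|\phi-\phi^S|\big)\,dx\le\eta T+C_{k,\eta}(1+\beta)^2.
\end{equation}

{\rm(ii)} Suppose that $u_+^2>\frac53\theta_+$. There are $\eta,c,\beta_0>0$ with the following property for every profile with $\beta\ge\beta_0$. If $|\phi(x_0)-\phi_+|+\beta|\phi'(x_0)|\le\eta$, then $\phi(x)>\frac12\phi_+$ for $|x-x_0|\le c\beta^2$.
\end{theorem}

\begin{remark}
In the original variables the thickness is thus at most of order $\eps+\lambda^2/\eps$, and in case {\rm(ii)} at least of order $\lambda^2/\eps$ when $\lambda\gg\eps$. The hypothesis of {\rm(ii)} holds for weak shocks, because $u_+^2-\frac53\theta_+\to1$ as the strength tends to zero.
\end{remark}

\begin{remark}
The profiles are weak solutions. We do not prove that they are smooth, unique or stable. Theorem \ref{thm.lim} applies to every profile, but it makes no claim about general solutions of the Cauchy problem. We do not know the sharp thickness when $u_+^2\le\frac53\theta_+$.
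\end{remark}

\subsection{Other relevant literature}
Navier-Stokes shock profiles of any strength were obtained by Gilbarg \cite{Gi}. For the cutoff Boltzmann equation, weak shock profiles were constructed in \cite{CN}; see also \cite{LY,MZ}, and \cite{DLiZ} for mixtures. The closest result to Theorem \ref{thm.ex} is due to Albritton, Bedrossian and Novack \cite{ABN}, who constructed smooth weak shock profiles for the Landau equation without a field. The non-cutoff Boltzmann case is in \cite{Wy}. All these kinetic constructions are perturbative. Euler limits with weak shocks for the Boltzmann equation are proved in \cite{Yu,CKK}, and a rarefaction limit for the Vlasov-Maxwell-Landau system in \cite{WXYZ}.

For plasmas, weak ion-acoustic shocks of the Navier-Stokes-Poisson system were studied in \cite{DLZ}. The picture of a shock as a slowly damped train of ion-acoustic waves goes back to Sagdeev \cite{Sa}. For travelling waves of the KdV-Burgers equation, convergence under the analogue of \eqref{regime} was proved by Perthame and Ryzhik \cite{PR}.

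\subsection{Ideas of the proof}
We solve a regularized problem in a long slab and adjust the potential at the outlet so that the transition takes place far from both walls. Pinning a front in a bounded domain is a device from combustion theory \cite{BNS}. Large stationary solutions of the Boltzmann equation in a slab were constructed in \cite{AN}. The only information available a priori comes from the three conserved fluxes and the entropy. Two degeneracies must be excluded with this information alone.

The first is that the ions become cold or dense. The inversion method of Desvillettes \cite{De}, localized at the scale of the cold core, shows that such a state either produces much entropy or carries a large entropy flux. The entropy flux is bounded, and this gives Lemma \ref{lem.cold}.

The second is that energy is carried by very fast ions, whose mean free path is of order $|v|^4$. The momentum flux controls only $v_1$, so there may be no slow population to exert friction on them. We use a Povzner inequality \cite{Po} with a weight that has a sharp concave peak on the plane $v_1=0$. The weight depends only on quantities conserved by the field, so no derivative of $\phi$ appears. This is why the estimates are uniform in $\beta$.

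Finally, over one Debye length a profile away from the end states must produce entropy of order at least $1/\beta$. This bounds the thickness by $\beta^2$. The matching lower bound comes from a function of $(\phi,\beta\phi')$ whose derivative is of order $\sqrt D/\beta$.

\section{Approximate problem and a priori assumption}\label{sec3}

Constants $c,C$ depend only on $U_-$ and on the order of the moments involved, unless stated otherwise. In particular they do not depend on $\beta$ or $n$.

For a large integer $n\ge1+\beta$ put
\[
\ell=n^{-3},\qquad \kappa=n^{-2},\qquad \vartheta=\min(1,n^6/\rho),
\]
and let $\mathcal SF=\nabla_v\cdot\big(M_-\nabla_v(F/M_-)\big)+M_--F$. On $0<x<n$ we consider
\begin{equation}\label{slab}
\left\{\begin{aligned}
&v_1\partial_xF-\phi'\partial_{v_1}F=\vartheta Q_\ell(F,F)+\kappa\mathcal SF,\qquad \beta^2\phi''=e^\phi-\rho,\\
&F(0,v)=e^{-\phi(0)/\theta_-}M_-\ \text{ for }v_1>0,\qquad \phi'(0)=0,\\
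&F(n,v)=M_-\ \text{ for }v_1<0,\qquad \phi(n)=\phi_b.
\end{aligned}\right.
\end{equation}
With $H(F|M)=F\ln(F/M)-F+M$, define
\begin{align*}
\cD&=\vartheta D+\kappa\int|\nabla_v\ln(F/M_-)|^2F\,dv,\\
\cG&=\int v_1H(F|M_-)\,dv+\theta_-^{-1}\big[J\phi-u_-(e^\phi-1-\tfrac12\beta^2\phi'^2)\big].
\end{align*}
Expanding $\ln M_-$ shows that $\cG-\cH(F)$ is a fixed affine function of $\bj$.

For the constant state $U=U_-+\big(\alpha_1/\sqrt{1+\theta_-},\,\alpha_2,\,\alpha_3\sqrt{2\theta_-/3}\big)$, Taylor's formula gives
\[
\theta_-\cG(U)=\tfrac12u_-|\alpha|^2+\alpha_2\big(\alpha_1\sqrt{1+\theta_-}+\alpha_3\sqrt{2\theta_-/3}\big)+O(|\alpha|^3).
\]
The quadratic part is positive definite by \eqref{super}. Since $(\rho,J,P)$ determines $U$ continuously, we can fix $0<\delta<\min(\frac12u_-,\phi_+)$ such that
\begin{equation}\label{delta}
|\ln\rho|\le\delta,\quad |\bj(U)-\bj_-|\le\delta,\quad \cG(U)\le0\quad\Longrightarrow\quad U=U_-.
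\end{equation}
The outlet potential $\phi_b$ is chosen so that the a priori assumption
\begin{equation}\label{gauge}
\mathcal N:=\max\Big\{\max_{[0,n/2]}|\phi|,\ \max_{[0,n]}|\bj-\bj_-|\Big\}=\delta
\end{equation}
holds. That this is possible is proved in Section \ref{sec8}.

\begin{proposition}\label{prop.slab}
There are $\phi_b\in[0,C]$ and a nonnegative axisymmetric solution of \eqref{slab} and \eqref{gauge} with $\phi\in C^1([0,n])$,
\[
\lv^nF\in L^2(0,n;H^1_v),\qquad \lv^{n-1}F\in C([0,n];L^2(|v_1|dv)),
\]
such that
\begin{equation}\label{ent}
\cG(0)\le0,\qquad \cG(n)\ge-C,\qquad \cG'\le-\cD+\kappa\theta_-^{-1}(1-\rho)\phi.
\end{equation}
\end{proposition}

From now on a \emph{solution} is either one of these slab solutions or a profile. For a profile we set $\ell=\kappa=0$ and $\vartheta=1$, so that $\cD=D$.

\begin{lemma}\label{lem.field}
Every solution satisfies $|\phi|+\beta|\phi'|\le C$ and $\int\cD\,dx\le C$. Moreover, for a.e.\ $x$,
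\begin{equation}\label{basic}
c\le J\le C,\qquad \Pi\le C,\qquad |\cH(F)|\le C.
\end{equation}
Consequently $\rho\ge J^2/\Pi\ge c$, $\vartheta\rho\ge c$ and $J/\rho\le C$.
\end{lemma}

\begin{proof}
The bounds on $J$, $P$ and $E$ follow from \eqref{gauge}, or from $\bj\equiv\bj_-$. At a critical point of $\phi$, \eqref{flux} gives $e^\phi\le P$. Hence $\phi\le C$. If $\phi$ takes negative values, it has a minimum point $x_0$ with $\phi'(x_0)=0$, and $x_0<n$ in the slab. Near $x_0$ we have $\Pi\le P$, so $\rho\ge J^2/P$. If $e^{\phi(x_0)}$ were smaller than $\inf J^2/P$, then $\phi''<0$ to the right of $x_0$, which is impossible. Thus $|\phi|\le C$.

In the slab, $\Pi(n)\le J(n)+K(n)+C\le C$, since the incoming data at $x=n$ are given. So $\beta|\phi'(n)|\le C$ by \eqref{flux}. Any interval of length $\beta$ contains a point where $\beta|\phi'|\le C$, and $\beta^2\phi''\le C$ everywhere. Comparing with such a point, or with an endpoint, on each side of $x$ gives $\beta|\phi'(x)|\le C$. Hence $\Pi\le C$.

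For a profile, the remaining bounds follow from Definition \ref{def}(b). In the slab, $\int_0^n\rho\,dx\le C(n+\beta)$ by the Poisson equation. The last term in \eqref{ent} is therefore $O(1/n)$ in $L^1(0,n)$, and the bounds on $\int\cD$ and $\cH$ follow.
\end{proof}

\section{Basic estimates}\label{sec4}

In the first three lemmas $F=F(v)\ge0$ is axisymmetric and satisfies \eqref{basic}. We assume that $\lv^{-3/2}\nabla\sqrt F\in L^2$ and that the moments which appear are finite.

\subsection{Spread in the transverse directions}

\begin{lemma}\label{lem.unc}
Let $\mathcal K(s)=\iint_{|z|\le s}|z|^2FF_*$. Then
\begin{align}
\mathcal K(s)&\le C\rho+Cs^{5/2}(\rho D)^{1/2},&&s\ge\ell,\label{U1}\\
\iint_{s<|z|\le1}|z|^jFF_*&\le C\rho s^{j-2}+C(\rho D)^{1/2},&&j=0,1,\ \ \ell\le s\le1,\label{U2}\\
\rho m_j&\le C\big(s^{j-2}\mathcal K(s)+s^{j-k}\rho m_k+1\big),&&2\le j<k,\ \ s\ge1.\label{U3}
\end{align}
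\end{lemma}

\begin{proof}
Since $\Delta_\sigma(\sigma_1^2/2)=1-3\sigma_1^2$, every $f\in H^1(\mathbb S^2)$ satisfies
\[
\|f\|_2^2\le3\|\sigma_1f\|_2^2+2\|\sigma_1f\|_2\|\nabla_\sigma f\|_2.
\]
Apply this to $f=\sqrt{FF_*}$ on each collision sphere with $|z|\le s$, where $a\ge s^{-3}$. As $\iint z_1^2FF_*\le2\rho\Pi$, we get \eqref{U1}. Summing \eqref{U1} over dyadic shells gives \eqref{U2}. By Jensen's inequality, $\rho m_j\le C\iint|z|^jFF_*+C\rho^2(J/\rho)^j$, and the last term is bounded. Splitting the integral at $|z|=s$ gives \eqref{U3}.
\end{proof}

\subsection{Cold and dense states}

\begin{lemma}\label{lem.inv}
Let $R>0$ satisfy $R\ge\ell$ and $\int_{|v|>R/10}F\le\rho/100$. Let $\mu$ be the probability density proportional to $e^{-|v|^2/R^2}F$, and put
\[
u_0=\int v_1\mu,\qquad \tau=\int v_2^2\mu,\qquad \gamma=1-2\tau/R^2,\qquad \Xi=\tau\nabla\ln F+\gamma v-u_0e_1.
\]
Then $|u_0|\le R$, $\tau\le R^2/100$, $\gamma\in[0.98,1]$, and
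\begin{equation}\label{inv}
\int|\Xi|^2F\,(R+|v|)^{-3}\,dv\le C\tau D/\rho.
\end{equation}
\end{lemma}

\begin{proof}
The choice of $R$ gives $\int e^{-|v|^2/R^2}F\ge0.98\rho$ and $\int|v|^2\mu\le R^2/50$. The first three claims follow. Put
\[
\mathbf q(v,w)=z\times(\nabla\ln F-\nabla\ln F_*)=z\times(\nabla\ln\mu-\nabla\ln\mu_*).
\]
For $j=2,3$, axisymmetry and an integration by parts in $w$ give
\[
\int w_j\,\mathbf q\,\mu_*\,dw=-\tau e_j\times\nabla\ln\mu(v)+(v-u_0e_1)\times e_j=-e_j\times\Xi(v).
\]
Hence $|\Xi|^2\le2\tau\int|\mathbf q|^2\mu_*\,dw$. Since $e^{-|w|^2/R^2}(R+|v|)^{-3}\le Ca$, this implies \eqref{inv}.
\end{proof}

\begin{lemma}\label{lem.cold}
Let $k\ge40$ and $Z=D+\rho m_k$, and assume that $\rho\ell^2\le1$.
\begin{itemize}
\item[(a)] $\rho^{8/5}\le C(1+Z)$.
\item[(b)] If $Z\le A$, then $\rho+m_k+\int\lv^{-3}|\nabla\sqrt F|^2\le C_A$. Hence $F$ lies in a set $\mathcal C_A$ that is compact for $\|\cdot\|_{k-1}$, is bounded in $L^3_{\rm loc}$, and on which $\cH$ is continuous.
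\item[(c)] If $Z\le A$ and $D\to0$ along a sequence, every limit point is a Maxwellian $M_U$.
\end{itemize}
\end{lemma}

\begin{proof}
\noindent\textbf{Step 1.} Let $R$ be as in Lemma \ref{lem.inv}, with $\rho^{-1/2}\le R\le R_*$. In this step constants may depend on $R_*$. Put $W=(R+|v|)^{-3}$. Since $\tau|\nabla\ln F|\le|\Xi|+2(R+|v|)$, Sobolev's inequality and \eqref{inv} give
\begin{equation}\label{sob}
\|FW\|_{L^3}\le C\int(|\nabla\ln F|^2+R^{-2})FW\le C\tau^{-2}(D+\rho^2).
\end{equation}
Let $\mathfrak m=1+\rho R^3+m_3+m_4$, so that $\int W^{-1}\lv F\le C\mathfrak m$. With $\eta=1/300$, H\"older's inequality gives
\[
\int W^{-1}F^{1-\eta}\le C\mathfrak m,\qquad \int W^{-1}F^{1+\eta}\le C\mathfrak m\|FW\|_{L^3}^{3\eta/2}.
\]
As $1+\ln^2F\le C(F^\eta+F^{-\eta})$, we obtain
\begin{equation}\label{Ups}
\Upsilon:=\frac{\tau D}\rho\int W^{-1}F(1+\ln^2F)\le C\tau^{0.99}\,\frac D\rho\,\mathfrak m\,(D+\rho^2)^{1/200}.
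\end{equation}
Let $S=\int F\ln F$. The integrals of $\partial_{v_1}F$ and $\partial_{v_1}F\ln F$ vanish, so
\[
\int\Xi_1F=\gamma J-u_0\rho,\qquad \int\Xi_1F\ln F=\gamma\cH(F)-u_0S.
\]
By \eqref{inv} both are $O(\Upsilon^{1/2})$. If $\Upsilon$ is small enough, the first identity gives $u_0\rho\ge J/2$, and the second then gives
\begin{equation}\label{S}
S\le C\rho.
\end{equation}

\noindent\textbf{Step 2.} To prove (a), suppose that $\rho$ is large and $Z\le\rho^{8/5}$. Let $s=s_0\rho^{-1/2}$ with a large constant $s_0$. If $|v_\perp|>s$, then $|v-w|>s$ for at least one of the two points $w=(w_1,\pm w_\perp)$. Thus, by \eqref{U2},
\[
\rho\int_{|v_\perp|>s}F\le2\iint_{|z|>s}FF_*\le C\big(\rho s^{-2}+(\rho D)^{1/2}+\rho m_k\big)\le C(s_0^{-2}\rho^2+\rho^{8/5}).
\]
Also $\int_{|v_1|>s}F\le Cs_0^{-2}\rho$. So $R=20s$ is admissible in Step 1, with $R_*=1$, and $\tau\le C/\rho$.

Next use \eqref{U1} and \eqref{U3} with $s=\rho^{1/100}$. For $j=2,3,4$,
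\[
\rho m_j\le C\big(s^2\rho+s^{9/2}\rho^{13/10}+s^{-36}\rho^{8/5}\big)\le C\rho^{1.35}.
\]
Hence $\mathfrak m\le C\rho^{0.35}$, and \eqref{Ups} gives $\Upsilon\le C\rho^{-0.99+0.6+0.35+0.01}=C\rho^{-0.03}$. So \eqref{S} holds. On the other hand, Gibbs' inequality gives $S\ge\rho\ln\rho-C\rho-\frac12m_2$. This is a contradiction for large $\rho$.

\noindent\textbf{Step 3.} If $Z\le A$, then $\rho+m_k\le C_A$ by (a), and a fixed large $R=R_A$ is admissible. Then $\Upsilon\le C_A\tau^{0.99}$. If $\tau$ is small, \eqref{S} gives $\int F\ln_+F\le C_A$. At the same time $\int_{|v|\le R}|v_\perp|^2F\le C\tau\rho$, so half of the mass lies in a set of measure at most $C_A\tau^{1/2}$. These two facts are incompatible for very small $\tau$. Therefore $\tau\ge c_A$, and (b) follows from \eqref{sob} and Rellich's theorem.

In case (c), \eqref{inv} shows that $\tau\nabla F+(\gamma v-u_0e_1)F\to0$ in $L^1_{\rm loc}$, with $\tau$, $\gamma$ and $u_0$ in compact ranges. The limit is therefore a Maxwellian.
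\end{proof}

We now return to solutions and put
\[
\cZ_k=\cD+\vartheta\rho m_k.
\]

\begin{lemma}\label{lem.abs}
For $k\ge40$, integers $1\le j<k$ and $\eta>0$, every solution satisfies, for a.e.\ $x$,
\begin{equation}\label{abs}
\rho^{8/5}\le C(1+\cZ_k),\qquad \rho+\vartheta\rho m_j\le\eta\cZ_k+C_\eta.
\end{equation}
\end{lemma}

\begin{proof}
If $\rho\ell^2\le1$, then $\vartheta=1$ and the first bound is Lemma \ref{lem.cold}(a). Otherwise $\rho>n^6$. Since $\rho^2\le\Pi\int|\partial_{v_1}\ln F|^2F$, we have $\cD\ge\kappa(c\rho^2-C\rho)\ge c\rho^{8/5}$.

For $j\ge2$ the second bound follows from the first, \eqref{U1}, \eqref{U3} and Young's inequality. For $j=1$ we have $\rho m_1\le\iint|z|FF_*+J\rho$. Use \eqref{U2} with $s=\max(\ell,\min(1,\rho^{-1/2}))$. Since $\vartheta\rho^2s+\rho/s\le C\rho^{3/2}$, we get
\[
\vartheta\rho m_1\le C\rho^{3/2}+C(\rho\cD)^{1/2}+C\vartheta\rho m_2.
\]
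This suffices because $\frac32<\frac85$.
\end{proof}

\section{Weighted estimates}\label{sec5}

\begin{proposition}\label{prop.tail}
For each $k\ge40$ there is $C_k$ such that $\int_\cI\cZ_k\,dx\le C_k$ on every unit interval $\cI$. This holds for every profile, and for every slab solution with $n$ large in terms of $k$.
\end{proposition}

We fix $k\ge43$ and prove the bound for $\cZ_{k-3}$. We shall choose, in this order, small constants $\eta_0,\eta_1,\nu,\eta_2$ and large constants $R_1,\Lambda,R_0$. Constants written $c_\nu,C_\nu$ do not depend on $\Lambda$ or $R_0$.

\subsection{The weight}
Let $b=2\phi+b_0$, where the constant $b_0$ is such that $1\le b\le C$. The quantities
\[
r=(|v|^2+b)^{1/2},\qquad \xi=(v_1^2+b)/r^2
\]
are annihilated by $v_1\partial_x-\phi'\partial_{v_1}$. Fix a point $x_0$, put $\omega=(1+|x-x_0|)^{-2}$, and let
\[
g(r)=r^k\Big(1+\frac{|x-x_0|}{\Lambda r^4}\Big)^{-2}.
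\]
Uniformly in $x$ and $\Lambda\ge1$,
\[
k\le rg'/g\le k+8,\qquad r^j|g^{(j)}|\le C_jg,\qquad g\le r^k,\qquad |\partial_xg|\le2g/(\Lambda r^4).
\]
Moreover $g\ge\omega r^k$ for $r\ge1$, and $g\le C_\Lambda\omega r^k(1+r)^8$ for all $r$.

Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The test function is
\begin{equation}\label{psi}
\psi=\chi(r/R_1)\,g(r)\Big[1-\eta_0\sqrt{\xi+\nu^2}+\eta_2\sgn\big((x_0-x)v_1\big)\chi(32\xi/\nu^2)\Big].
\end{equation}
For large $R_1$ it is nonnegative, smooth in $v$, and zero for $|v|\le1$.

Put $t=v_1/|v|$ and $h(t)=\sqrt{t^2+\nu^2}$. For $|v|\ge2R_1$, the function $\psi$ differs from $g(|v|)(1-\eta_0h(t))$ by a term whose derivatives of order $j\le2$ are at most $C_\nu(\eta_2+R_1^{-2})g|v|^{-j}$. We choose $\eta_2$ and $R_1$ so that this is at most $\eta_0g|v|^{-j}$. Since $h$ and $h'$ are bounded uniformly in $\nu$, we get, for $|v|\ge2R_1$ and with $g=g(|v|)$,
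\begin{equation}\label{hess}
\begin{aligned}
\nabla\psi&=\nabla g+O(\eta_0g/|v|),\\
\nabla^2\psi&=\nabla^2g-\eta_0gh''(t)\,\nabla t\otimes\nabla t+O(\eta_0g/|v|^2).
\end{aligned}
\end{equation}
The implied constants depend only on $k$, and $0\le h''\le1/\nu$.

\subsection{A Povzner inequality}
Let $V=(|v|^2+|w|^2)^{1/2}$, which is constant on collision spheres. Define
\[
\Gamma=\{V\ge R_0\}\cap\Big(\{\min(|v_1|,|w_1|)<\tfrac14\nu V\}\cup\{|v_1|+|w_1|<\nu V\}\Big).
\]
This set is invariant under separate rotations of $v$ and $w$ about the $e_1$ axis. Let $\alpha\in[-\pi,\pi]$ be the angle between $v_\perp$ and $w_\perp$, and write $[\,\cdot\,]$ for the average over $\alpha$.

\begin{lemma}\label{lem.pov}
The constants can be chosen so that $[a\,\cL\psi]\le-g(V)V^{-3}$ on $\Gamma$.
\end{lemma}

\begin{proof}
\noindent\textbf{Case 1: one particle is slow.} Say $|w|\le\eta_1|v|$. The terms containing $h''$ contribute negatively to $\cL\psi$, and we discard them. The remaining derivatives at $w$ contribute at most $C\eta_1^{k-2}g(|v|)$ if $|w|\ge2R_1$, and at most $C_\nu R_0^{2-k}g(|v|)$ otherwise. At $v$ we have
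\[
A(z):\nabla^2g-4z\cdot\nabla g=-2|v|g'+O(\eta_1g)\le(-2k+C\eta_1)g.
\]
For small $\eta_0,\eta_1$ and large $R_0$, \eqref{hess} gives $\cL\psi\le-kg(|v|)\le-\frac k2g(V)$. Since $1\le|z|\le\sqrt2V$, the claim follows.

\noindent\textbf{Case 2: both particles are fast.} Now $|v|,|w|\ge\eta_1V/2$, and by symmetry we may assume $|w_1|\le\nu V$. In this case $c$ and $C$ may depend on $\eta_0,\eta_1$, but not on $\nu$. For small $\nu$ we have $|w_\perp|\ge cV$.

Let $w^\circ$ be the rotation of $w$ into the meridian half-plane of $v$, and let $d=|v-w^\circ|$. Then
\[
|z_\perp|\ge cV|\alpha|,\qquad c(d+V|\alpha|)\le|z|\le d+V|\alpha|.
\]
At $w$ we have $|t|\le C\nu$, $h''(t)\ge c/\nu$ and $\nabla t=(e_1-tw/|w|)/|w|$. Hence
\[
A(z):(\nabla^2\psi+\nabla^2\psi_*)\le g(V)V^{-2}\big(-c\nu^{-1}|z_\perp|^2+C|z|^2\big).
\]
Let $\psi_s$ denote the derivative of $\psi$ with respect to $|v_\perp|$. By axisymmetry,
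\begin{align*}
z\cdot(\nabla\psi-\nabla\psi_*)={}&(v-w^\circ)\cdot(\nabla\psi(v)-\nabla\psi(w^\circ))\\
&+(1-\cos\alpha)\big(|w_\perp|\psi_s(v)+|v_\perp|\psi_s(w)\big).
\end{align*}
By \eqref{hess} this is at most $Cg(V)V^{-2}\big(d\min(d/\nu,V)+|z|^2\big)$ in absolute value.

Put $d_\ell=d+\ell$ and $\mathfrak l=\ln(2+V/d_\ell)$. Since $a$ is comparable to $(d_\ell+V|\alpha|)^{-3}$,
\[
[a|z_\perp|^2]\ge c\,\mathfrak l/V,\qquad [a|z|^2]\le C\,\mathfrak l/V,\qquad [a]\le C/(Vd_\ell^2).
\]
Therefore
\[
[a\,\cL\psi]\le g(V)V^{-3}\big(-c\,\mathfrak l/\nu+C\,\mathfrak l+C\min(1/\nu,V/d_\ell)\big).
\]
If $V/d_\ell\le\nu^{-1/2}$, the minimum is at most $\nu^{-1/2}$. Otherwise $\mathfrak l\ge\frac12\ln(1/\nu)$. In both cases the bracket is at most $-1$ for small $\nu$.
\end{proof}

\subsection{Proof of Proposition \ref{prop.tail}}
Put
\[
\cM(x)=\int g(|v|)|v|^{-3}F\,dv,\qquad X=\operatorname*{ess\,sup}_x\int_{|v_1|\ge\nu|v|/4,\ |v|\ge2R_1}|v|^{k+1}F\,dv.
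\]
For a slab solution $X<\infty$ by Proposition \ref{prop.slab}. For a profile, consider the moment $\int|v_1|\chi(r/R_1)\chi(32\xi/\nu^2)r^kF$. It and its $x$-derivative are uniformly locally integrable, so it is bounded, and again $X<\infty$.

\noindent\textbf{Step 1: the collision term.} Let
\begin{gather*}
\Omega_0=\{V<R_0\},\qquad \Omega_1=\{V\ge R_0,\ |z|<\tfrac12\nu V,\ |v_1+w_1|\ge\nu V\},\\
\mathcal O=\{V\ge R_0,\ \min(|v_1|,|w_1|)\ge\tfrac14\nu V\}.
\end{gather*}
The sets $\Omega_0,\Omega_1,\Gamma$ are disjoint. The first two are unions of collision spheres, and $\Omega_1\subset\mathcal O$. Every other pair lies in $\mathcal O$ and has $|z|\ge\frac12\nu V$, because $|v_1|+|w_1|=\max(|v_1+w_1|,|z_1|)$. For such a pair $a|\cL\psi|\le C_\nu g(V)V^{-3}$.

In $\mathcal O$ both speeds are comparable to $V$, and $|w_1|\ge\nu R_0/4$. We take $\nu R_0\ge8R_1$. The bound on $\Pi$ and the definition of $X$ then give
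\begin{align*}
\iint_{\mathcal O}g(V)V^{-3}FF_*&\le C_\nu R_0^{-2}\cM,\\
\iint_{\mathcal O}g(V)^2V^{-3}FF_*&\le C_\nu R_0^{-1}X\cM.
\end{align*}
On $\Omega_1$ we have $|z|^{-1}|\nabla\psi-\nabla\psi_*|^2\le C_\nu g(V)^2V^{-3}$. By \eqref{CS}, the contribution of $\Omega_1$ to \eqref{weak} is at most $\frac18\rho\cM+C_\nu R_0^{-1}XD$.

On $\Omega_0$ the function $\nabla\psi$ is $C\omega$-Lipschitz and vanishes on the unit ball. So \eqref{CS} bounds the contribution of $\Omega_0$ by $D+C\omega\rho m_2$. Here and below $C$ may depend on $\Lambda$ and $R_0$. Finally,
\[
\iint_{V\ge R_0}g(V)V^{-3}FF_*\ge\rho\cM-C\omega\rho m_2.
\]
Together with Lemma \ref{lem.pov}, these bounds give, for large $R_0$,
\begin{equation}\label{coll}
\langle Q_\ell,\psi\rangle\le-\tfrac14\rho\cM+(1+C_\nu R_0^{-1}X)D+C\omega\rho m_2.
\end{equation}

\noindent\textbf{Step 2: the other terms.} For $x\ne x_0$ the transport operator acts only on the explicit dependence of $g$ on $x$. Its contribution is at most $C'\cM/\Lambda$, where $C'$ depends only on $k$. Since $\vartheta\rho\ge c$, we can fix $\Lambda$ so that this is at most $\frac18\vartheta\rho\cM$. Next,
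\[
\langle\mathcal SF,\psi\rangle=\int F\big(\Delta\psi-\theta_-^{-1}(v-u_-e_1)\cdot\nabla\psi-\psi\big)+\int M_-\psi\le C\omega(1+\rho),
\]
because by \eqref{hess} the bracket is negative for large $|v|$.

We also have $\omega m_{k-3}\le\cM+\omega m_2$. By \eqref{abs} this implies $\omega\cZ_{k-3}\le C(\cD+\vartheta\rho\cM+\omega)$. Using \eqref{abs} once more to absorb $\omega(\rho+\vartheta\rho m_2)$, we arrive at
\begin{equation}\label{ode}
\frac d{dx}\int v_1F\psi\,dv+c\,\omega\cZ_{k-3}\le(C+C_\nu R_0^{-1}X)\cD+C\omega\qquad(x\ne x_0).
\end{equation}

\noindent\textbf{Step 3: integration.} Integrate \eqref{ode} on both sides of $x_0$. In the slab, the outgoing boundary terms have a favourable sign since $\psi\ge0$, and the incoming ones are bounded. For a profile, the boundary terms tend to zero along suitable sequences $x\to\pm\infty$, by Definition \ref{def}(a) and the factor $\omega$. At $x_0$, the jump of the sign in \eqref{psi} produces on the left-hand side the term
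\[
2\eta_2\int|v_1|\chi(r/R_1)\chi(32\xi/\nu^2)r^kF(x_0)\,dv\ge c_\nu\int_{|v_1|\ge\nu|v|/4,\ |v|\ge2R_1}|v|^{k+1}F(x_0)\,dv.
\]
Since $\int\cD\le C$, taking the supremum over $x_0$ gives
\[
c_\nu X\le C+C_\nu R_0^{-1}X.
\]
We fix $R_0$ so large that the last term is absorbed. Then $X\le C$, and hence $\int\omega\cZ_{k-3}\,dx\le C$ for every $x_0$. \qed

\medskip
By \eqref{abs} and Proposition \ref{prop.tail}, the quantities $\rho$, $m_j$ and $\vartheta\rho m_j$ are equi-integrable on unit intervals. The same two results, with Lemma \ref{lem.field}, give the bounds stated in Theorem \ref{thm.ex}.

\section{Existence of shock profiles}\label{sec6}

\subsection{Intervals with small entropy production}

\begin{lemma}\label{lem.rig}
Let $(F_i,\phi_i)$ be profiles with arbitrary parameters $\beta_i$, or slab solutions with fixed $\beta$ and $n\to\infty$. Let $\cI_i$ be intervals of length $L_i\ge1$, with $L_i$ fixed in the slab case, such that
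\[
L_i\int_{\cI_i}\cD_i\,dx\to0.
\]
Map $\cI_i$ affinely onto $(0,1)$. Along a subsequence, there are a state $U$ and a constant $\bar\phi$ such that
\[
\|F_i-M_U\|_k+|\phi_i-\bar\phi|+|\cH(F_i)-\cH(M_U)|\to0\quad\text{in }L^1(0,1)\text{ for every }k.
\]
If $L_i\ge\beta_i$, then also $\bar\phi=\ln\rho$ and $\bj_i\to\bj(U)$. If in addition $\beta_i$ and $L_i$ are fixed, then $\phi_i\to\bar\phi$ in $C^1$.
\end{lemma}

\begin{proof}
The four functions $\psi=1$, $|v_\perp|^2$, $v_1^2+2\phi$ and $(v_1^2+2\phi)^2$ are annihilated by the transport operator. By \eqref{CS} and Proposition \ref{prop.tail}, the variation of $\int v_1F_i\psi$ over $\cI_i$ is at most $C(L_i\int_{\cI_i}\cD_i)^{1/2}+C\kappa L_i$, which tends to zero. So along a subsequence these four moments converge uniformly to constants.

For a Maxwellian the four moments are
\[
J,\qquad 2J\theta,\qquad J(\zeta+3\theta),\qquad J(\zeta^2+6\theta\zeta+4\theta u^2+15\theta^2),\qquad\text{where }\zeta=u^2+2\phi.
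\]
Since $J>0$, they determine $(\rho,u,\theta,\phi)$ uniquely.

Outside a subset of $(0,1)$ of measure $C/A+o(1)$, we have $\cZ_{40}\le A$ and $\cD_i=o(1)$. On the remaining set, Lemma \ref{lem.cold} shows that every limit point of $(F_i(x),\phi_i(x))$ is a Maxwellian state with these four moments. Hence the convergence holds in measure, and in $L^1$ by equi-integrability.

If $L_i\ge\beta_i$, the Poisson equation becomes $\tilde\beta_i^2\phi_i''=e^{\phi_i}-\rho_i$ with $\tilde\beta_i=\beta_i/L_i\le1$. Its limit in distributions is $\rho=e^{\bar\phi}$. Testing it with $\phi_i-\bar\phi$ times a cutoff shows that $\tilde\beta_i\phi_i'\to0$ in $L^2_{\rm loc}(0,1)$. Thus $\bj_i\to\bj(U)$. For fixed $\beta_i$ and $L_i$, the sequence $\phi_i''$ is bounded in $L^{8/5}$, which gives the convergence in $C^1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.ex}}
Fix $\beta$, put $L=1+\beta$, and let $(F_n,\phi_n)$ be the slab solutions. We pass to subsequences without comment. Testing \eqref{slab} with $1$, $v_1$ and $\frac12|v|^2+\phi$ gives $|\bj_n'|\le C\kappa(1+\rho+m_2)$. So the oscillation of $\bj_n$ on $[0,n]$ is $O(1/n)$.

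\noindent\textbf{Step 1: location of the transition.} Since $\int\cD_n\le C$, there are intervals $\cI_n\subset[n/4,n/2]$ of length $L$ with $\int_{\cI_n}\cD_n\to0$. Let $U$ be the state given by Lemma \ref{lem.rig}, and choose $y_n\in\cI_n$ with $\cG_n(y_n)\to\cG(U)$. By \eqref{gauge} and \eqref{ent}, $U$ satisfies the hypotheses of \eqref{delta}. Hence $U=U_-$, and therefore
\[
\max_{[0,n]}|\bj_n-\bj_-|\to0,\qquad \int_0^{y_n}\cD_n\,dx\to0.
\]
For large $n$, \eqref{gauge} now provides $x_n\le n/2$ with $|\phi_n(x_n)|=\delta$.

If $x_n\le y_n-L$ infinitely often, Lemma \ref{lem.rig} on $[x_n,x_n+L]$ yields a state with flux $\bj_-$ and $|\ln\rho|=\delta$. This contradicts Lemma \ref{lem.RH}, since $0<\delta<\phi_+$. Thus $x_n\to\infty$ and $n-x_n\to\infty$. We translate $x_n$ to the origin.

\noindent\textbf{Step 2: compactness.} By \eqref{abs} and Proposition \ref{prop.tail}, $\phi_n\to\phi$ in $C^1_{\rm loc}(\R)$. For $\psi\in C_c^\infty(\R^3)$, \eqref{CS} gives
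\begin{equation}\label{equi}
\vartheta|\langle Q_\ell,\psi\rangle|\le C_\psi\cD^{1/2}(\vartheta\rho m_1)^{1/2},
\end{equation}
and the right-hand side is locally equi-integrable. The moments $\int v_1F_n\psi\,dv$ are therefore bounded in $W^{1,1}_{\rm loc}$. We may assume that they converge a.e.\ for all $\psi$ in a countable dense set.

These moments separate the points of the compact set $\mathcal C_A$ of Lemma \ref{lem.cold}. Hence finitely many of them control the $L^1$ distance on $\mathcal C_A$ up to any prescribed error. In each unit interval, $F_n(x)\in\mathcal C_A$ outside a set of measure $C/A$. It follows that $F_n$ is Cauchy in measure as an $L^1_v$-valued function. By equi-integrability, $\|F_n-F\|_k\to0$ in $L^1_{\rm loc}(\R)$ for every $k$, and we may assume that this also holds a.e. By Fatou's lemma, $F$ satisfies Definition \ref{def}(a).

On $\mathcal C_A$ the functional $\cH$ is continuous. So is \eqref{weak}, jointly in $F$ and $\ell$, because $a|\cL\psi|\le C_\psi/|z|$ and $\mathcal C_A$ is bounded in $L^3_{\rm loc}$. Thus $\cH(F_n)$ and the collision terms converge in measure, and in $L^1_{\rm loc}$ by \eqref{basic} and \eqref{equi}. So $(F,\phi)$ solves \eqref{steady}, with $\bj\equiv\bj_-$.

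On $\mathcal C_A$, strong convergence of $F_n(x)$ implies weak convergence of $\sqrt{F_n(x)}$ in $H^1_{\rm loc}$. Hence, for a.e.\ $x$ and every $\eta>0$,
\[
D(F(x))\le\liminf_{n\to\infty}\,(\cD_n+\eta\cZ_{40,n})(x).
\]
Fatou's lemma and \eqref{ent} give $\frac d{dx}\cH(F)+D\le0$ after letting $\eta\to0$.

\noindent\textbf{Step 3: end states.} The limit inherits the bounds of Lemma \ref{lem.field} and Proposition \ref{prop.tail}. The proof of Lemma \ref{lem.rig} uses only these bounds and the equation, so it applies to translates of $(F,\phi)$.

Since $\int D\,dx<\infty$, every sequence of translates going to $\pm\infty$ has a subsequence converging to $U_-$ or to $U_+$. As $\phi$ is continuous and $\phi_-\ne\phi_+$, there is a single limit at each end. At $-\infty$ it is $U_-$, because $|\phi|\le\delta$ for $x\le0$.

Suppose that $D=0$ a.e. Then Lemma \ref{lem.rig} shows that $(F,\phi)$ equals $U_-$ or $U_+$ near the origin, which contradicts $|\phi(0)|=\delta$. Hence the limit of $\cH(F)$ at $+\infty$ is strictly smaller than $\cH(M_-)$. So the state at $+\infty$ is $U_+$, and $(F,\phi)$ is a profile. \qed

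\section{Thickness and the quasineutral Euler limit}\label{sec7}

\subsection{Proof of Theorem \ref{thm.lim}(i)}
Let $L=1+\beta$ and divide $\R$ into the intervals $[iL,(i+1)L]$, $i\in\mathbb Z$. We claim that there is $\eta'>0$, independent of $\beta$ and of the centred profile, such that on each of these intervals $\cI$,
\[
L\int_\cI D\,dx\le\eta'\quad\Longrightarrow\quad\int_\cI\big(\|F-M^S\|_k+|\phi-\phi^S|\big)\,dx\le\tfrac12\eta L.
\]
Otherwise Lemma \ref{lem.rig} applies to a sequence of counterexamples, which we may take on one side of the origin. Its limit is $U_-$ or $U_+$ by Lemma \ref{lem.RH}. The convergence of $\cH$ and the centring show that it is the state belonging to that side, a contradiction.

Since $\int D\le C$, at most $CL/\eta'$ intervals violate the hypothesis. Each of them contributes at most $C_kL$ to the integral. This proves \eqref{upper}. \qed

\subsection{Proof of Theorem \ref{thm.lim}(ii)}
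Put $p=\beta\phi'$. By \eqref{flux}, the moments $(J,\Pi,K)$ are functions of $(\phi,p)$.

\noindent\textbf{Step 1: a slowly varying quantity.} The density of a Maxwellian with moments $(J,\Pi,K)$ solves
\[
K\rho^2-5J\Pi\rho+4J^3=0.
\]
Since $u_+^2>\frac53\theta_+$, near $(\phi_+,0)$ there are two such Maxwellians $M_1$ and $M_2$. They depend smoothly on $(\phi,p)$ and have densities $\rho_1<\rho_2$, and $M_1=M_+$ at $(\phi_+,0)$. They are the two sides of an ordinary shock of a monatomic gas, so $M_2$ has the larger specific entropy. Thus $\cH(M_2)<\cH(M_+)$ near $(\phi_+,0)$.

Let $(\rho_1,u_1,\theta_1)$ be the state of $M_1$, and let $\Sigma(\phi,p)=\ln(\theta_1^{3/2}/\rho_1)$. The Gibbs relation reads $J\theta_1\,d\Sigma=\frac12dK-u_1\,d\Pi$, that is,
\begin{equation}\label{gibbs}
\rho_1\theta_1\,d\Sigma=(e^\phi-\rho_1)\,d\phi-p\,dp.
\end{equation}
So $(\phi_+,0)$ is a critical point of $\Sigma$. At this point $\partial_\phi\rho_1=\rho_+/(u_+^2-\frac53\theta_+)$, which exceeds $\rho_+$ by Lemma \ref{lem.RH}. Hence it is a strict local maximum. Fix a closed disc $\mathcal V\subset\{\phi>\frac12\phi_+\}$ centred there, on which all these properties hold and $\Sigma$ is maximal only at the centre. Along a profile, as long as $(\phi,p)\in\mathcal V$, \eqref{gibbs} and the Poisson equation give
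\begin{equation}\label{slow}
\frac{d\Sigma}{dx}=\frac{p\,(\rho-\rho_1)}{\beta\rho_1\theta_1}.
\end{equation}

\noindent\textbf{Step 2: moment identities.} On each collision sphere the polynomials
\[
\Psi_1=|z|^2-3z_1^2,\qquad \Psi_2=(v_1+w_1)\Psi_1,\qquad \Psi_3=3z_1\,z\cdot(v+w)-(v_1+w_1)|z|^2
\]
satisfy $\Delta_\sigma\Psi_i=-6\Psi_i$. Integrating by parts in $\sigma$, we get
\[
\Big|\iint\Psi_iFF_*\Big|\le C\mathcal E,\qquad \mathcal E:=\big(D\rho(m_7+m_9)\big)^{1/2}.
\]
Let $N=\int v_1(v_1^2-|v_\perp|^2)F\,dv$. Expanding the products gives
\begin{align*}
\iint\Psi_1FF_*&=2(\rho m_2-3\rho\Pi+2J^2),\\
\iint\Psi_2FF_*&=-\rho K+2Jm_2+2J\Pi-3\rho N,\\
\iint\Psi_3FF_*&=4(\rho K-2Jm_2+J\Pi).
\end{align*}
Eliminating $m_2$, we obtain
\begin{equation}\label{two}
|\rho N-J\Pi|\le C\mathcal E,\qquad \frac K\rho\,|\rho-\rho_1|\,|\rho-\rho_2|\le C\mathcal E.
\end{equation}

\noindent\textbf{Step 3: selection of the root.} Let $\cI$ be an interval of length one on which $(\phi,p)\in\mathcal V$. On $\cI$, the variation of $(\phi,p)$ is $O(1/\beta)$. Since $N'=\langle Q,v_1^2-|v_\perp|^2\rangle-2J\phi'$, the variation of $N$ is at most $C(\int_\cI D)^{1/2}+C/\beta$.

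Suppose that $\int_\cI D\to0$ and $\beta\to\infty$ along a sequence. By Lemma \ref{lem.rig}, $F$ converges to $M_1$ or $M_2$. The bound $\cH(F)\ge\cH(M_+)$ excludes $M_2$. For $M_1$ we have $N=J\Pi/\rho_1$. Hence $N-J\Pi/\rho_1$ is as small as we wish, uniformly on $\cI$, provided that $\int_\cI D\le\eta''$ and $\beta\ge\beta_0$ for suitable $\eta''$ and $\beta_0$.

On such an interval we claim that
\begin{equation}\label{lin}
|\rho-\rho_1|\le C\mathcal E.
\end{equation}
Where $\mathcal E$ is small, the first inequality in \eqref{two} keeps $\rho$ close to $\rho_1$ and away from $\rho_2$, and the second gives \eqref{lin}. Elsewhere, the second inequality gives $\rho\le C(1+\mathcal E)\le C\mathcal E$, and \eqref{lin} holds again.

\noindent\textbf{Step 4: conclusion.} Suppose that $(\phi,p)\in\mathcal V$ between $x_0$ and $x$. Divide this range into unit intervals and a remainder. At most $C/\eta''$ of the intervals have $\int_\cI D>\eta''$. On these, and on the remainder, we use $\int_\cI\rho\le C$. On the others we use \eqref{lin} and Proposition \ref{prop.tail}. Then \eqref{slow} gives
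\[
|\Sigma(x)-\Sigma(x_0)|\le C\beta^{-1}\big(1+|x-x_0|^{1/2}\big).
\]
If $\eta$ is small, $\Sigma(x_0)$ exceeds $\max_{\partial\mathcal V}\Sigma$ by a fixed amount. After increasing $\beta_0$, we conclude that $(\phi,p)$ cannot reach $\partial\mathcal V$ within distance $c\beta^2$ of $x_0$. \qed

\subsection{Proof of Theorem \ref{thm.rough}}
Let $(F_\beta,\phi_\beta)$ be a centred profile with $\beta=\lambda/\eps$. Then $(F_\beta,\phi_\beta)(x/\eps)$ is a steady solution of \eqref{vpl}, which proves (i).

By \eqref{upper}, its distance from $(M^S,\phi^S)$ in $L^1(-T,T)$ is at most $\eta T+C_{k,\eta}(\eps+\lambda)^2/\eps$. This proves (ii).

For (iii), pass to a subsequence with $\lambda^2/\eps\ge c>0$, so that $\beta\to\infty$. Suppose that some translates converge to $M^S$. Then there are points $x_\pm\to0$ at which $\|F-M_\pm\|_3\to0$. Since $E$ and $P$ are constant, \eqref{flux} gives $\phi(x_\pm)\to\phi_\pm$ and $\lambda\partial_x\phi(x_+)\to0$. By Theorem \ref{thm.lim}(ii), $\phi>\frac12\phi_+$ within distance $c\lambda^2/\eps$ of $x_+$. This contradicts $\phi(x_-)\to0$. \qed

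\section{Appendix}\label{sec8}

Here we prove Proposition \ref{prop.slab}. In Steps 1--3, constants may depend on $n$ and $\beta$.

\noindent\textbf{Step 1: traces.} We recall a form of the trace theorem of Baouendi and Grisvard \cite{BG}. Let
\[
f\in L^2(0,n;H^1_v),\qquad |v_1|^{1/2}f\in L^2,\qquad v_1\partial_xf\in L^2(0,n;H^{-1}_v).
\]
Then $f\in C([0,n];L^2(|v_1|dv))$. Moreover, for $B\in C^2$ with $B(0)=B'(0)=0$ and $B''$ bounded,
\[
\frac d{dx}\int v_1B(f)\,dv=\langle v_1\partial_xf,B'(f)\rangle.
\]
By reflection and mollification in $x$, it suffices to bound $\sup_x\int|v_1|f^2$ when $f$ is smooth in $x$. On $\{v_1>0\}$ put $\tilde f=f(v_1,v_\perp)-f(2v_1,v_\perp)$. Then $\tilde f\in L^2H^1_0$ and $v_1\partial_x\tilde f\in L^2H^{-1}$ on this half-space, which bounds $\sup_x\int v_1\tilde f^2$. Finally $\|f\|\le2\|\tilde f\|$ in $L^2(v_1dv)$ on the half-space. The side $v_1<0$ is treated in the same way.

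Bounded sets of such functions are relatively compact in $L^2_{\rm loc}$. This follows from the Aubin-Lions lemma on $\{|v_1|>\eta\}$ and from $\int_{|v_1|\le\eta}f^2\,dv\le C\eta\|f\|_{H^1_v}^2$.

\noindent\textbf{Step 2: a linear problem.} Under the condition $\mathcal N\le\delta$, the boundary data in \eqref{slab} give $E(n)\ge\frac12u_-\phi_b-\int|v|^3M_-$. Hence we can fix $\phi_*$, depending only on $U_-$, such that
\begin{equation}\label{star}
\mathcal N\le\delta\quad\Longrightarrow\quad\phi_b<\phi_*.
\end{equation}

Let $\phi_b\in[0,\phi_*]$, and let $f\ge0$ be axisymmetric with $\|f\|_{L^1}\le C_1$. Convex minimization gives a unique solution $\phi_f$ of $\beta^2\phi''=e^\phi-\rho_f$ with $\phi'(0)=0$ and $\phi(n)=\phi_b$. It is bounded in $C^1$, and depends continuously on $(\rho_f,\phi_b)\in L^1\times\R$. By comparison with the case $\rho_f=0$, $\phi_b=0$, it has a lower bound independent of $C_1$. So the incoming mass flux in \eqref{slab} is at most some $C_2$ independent of $C_1$. We fix $C_1=n+C_2/\kappa$.

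The coefficients $\mathsf A_f=\vartheta_f\,(aA)*f\ge0$ and $\mathsf B_f=-2\vartheta_f\,(az)*f$ are bounded, since $\vartheta_f\rho_f\le n^6$. Put
\[
\mathcal A_fF=\kappa F-\nabla_v\cdot\Big[(\mathsf A_f+\kappa)\nabla_vF+\Big(\phi_f'e_1-\mathsf B_f+\frac\kappa{\theta_-}(v-u_-e_1)\Big)F\Big].
\]
When we test with $\lv^{2q}F$, the linear drift contributes $\kappa\theta_-^{-1}(q-\frac32+o(1))\lv^{2q}F^2$ for large $|v|$. For $q\ge n$ large enough, this dominates the other zero order terms outside a ball $B_R$. Thus
\begin{equation}\label{gar}
\int\mathcal A_fF\,\lv^{2q}F\,dv\ge c\|\lv^qF\|_{H^1_v}^2-C\|F\|_{L^2(B_R)}^2.
\end{equation}
For large $\Lambda$ and $\lv^qf\in L^2$, consider
\begin{equation}\label{linear}
v_1\partial_xF+\mathcal A_fF+\Lambda F=\Lambda f+\kappa M_-,
\end{equation}
with the incoming data of \eqref{slab} for $\phi=\phi_f$.

We use Lions' theorem \cite{Li}. It states that a bilinear form which is continuous in its first argument and coercive on a continuously embedded space of test functions represents every bounded functional on that space. Take test functions that have compact support in $v$ and vanish on the outgoing boundary. By \eqref{gar}, we obtain a solution of \eqref{linear} with $\lv^qF\in L^2H^1_v$.

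Step 1 applies to $\lv^{q-1}F$. It justifies testing with $\lv^{2q}F$, or with its negative part, times a cutoff in $v$ that is then removed. Hence the solution $F=T(f,\phi_b)$ is unique, nonnegative and axisymmetric.

\noindent\textbf{Step 3: a fixed point.} Integrating \eqref{linear} gives $(\Lambda+\kappa)\|F\|_{L^1}\le\Lambda C_1+\kappa n+C_2$, so $\|F\|_{L^1}\le C_1$. The compactness in Step 1 and Ehrling's lemma give, for every $\eta>0$,
\[
\|F\|^2_{L^2((0,n)\times B_R)}\le\eta\big(\|\lv^qF\|_{L^2H^1_v}^2+\|f\|_{L^2}^2\big)+C_\eta.
\]
The energy estimate based on \eqref{gar} then yields
\[
(\Lambda+c)\|\lv^qF\|_{L^2}^2\le(\Lambda+\tfrac12c)\|\lv^qf\|_{L^2}^2+C.
\]
So for large $C_3$ the map $T(\cdot,\phi_b)$ preserves the set
\[
\mathcal B=\{f\ge0\text{ axisymmetric}:\ \|f\|_{L^1}\le C_1,\ \|\lv^qf\|_{L^2}\le C_3\},
\]
which is closed and convex in $L^2$.

The range of $T$ is relatively compact in $L^2$ by Step 1. If $f$ converges in $\mathcal B$, the coefficients converge boundedly and in measure. By uniqueness, $T$ is therefore continuous. The moments $J,\Pi,K$ of $T(f,\phi_b)$ are bounded in $H^1(0,n)$. Hence $\mathcal N$, evaluated on $(T(f,\phi_b),\phi_f)$, is continuous too.

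Let $\pi$ be the projection of $\R$ onto $[0,\phi_*]$. By Schauder's theorem, the map
\[
(f,\phi_b)\mapsto\big(T(f,\phi_b),\ \pi(\phi_b+\delta-\mathcal N)\big)
\]
has a fixed point, and this point solves \eqref{slab}. In view of \eqref{star}, either $\mathcal N=\delta$, or $\phi_b=0$ and $\mathcal N>\delta$.

\noindent\textbf{Step 4: the entropy inequality.} Test \eqref{slab} with $\ln((F+\eta)/M_-)$, which is allowed by Step 1, and let $\eta\to0$. The diffusion terms and $\int M_-\ln(F+\eta)$ converge monotonically, and the other terms by dominated convergence. In particular, the Fisher information is finite. The field term gives $-\theta_-^{-1}\phi'(J-u_-\rho)$. Using $J'=\kappa(1-\rho)$ and the Poisson equation, we obtain
\begin{equation}\label{id}
\cG'=-\cD-\kappa\int(F-M_-)\ln(F/M_-)\,dv+\kappa\theta_-^{-1}(1-\rho)\phi.
\end{equation}

At $x=0$, where $\phi'=0$,
\[
\cG=\int v_1H\big(F\,|\,e^{-\phi/\theta_-}M_-\big)\,dv-u_-\Big[e^{-\phi/\theta_-}-1+\frac{e^\phi-1}{\theta_-}\Big]\le0.
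\]
Indeed, the integrand vanishes for $v_1>0$, and the bracket is nonnegative by convexity. At $x=n$ we have $\int v_1H(F|M_-)\ge0$. So $\cG(n)\ge0$ if $\phi_b=0$, and $\cG(n)\ge-C$ if $\mathcal N\le\delta$.

Suppose that $\phi_b=0$. Then
\[
\int_0^n(1-\rho)\phi\,dx=-\int_0^n\big[\phi(e^\phi-1)+\beta^2\phi'^2\big]\,dx\le0.
\]
Since $\cG(n)-\cG(0)\ge0$, integrating \eqref{id} forces $\phi=0$ and $F=M_-$. Then $\mathcal N=0$, which excludes the second alternative of Step 3. Thus $\mathcal N=\delta$, and \eqref{ent} follows from \eqref{id}. \qed

\end{document}
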